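# Entire curves tangent to foliations and Lang's hyperbolicity conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lang conjectured that a projective variety is hyperbolic when all its subvarieties are of general type. We study this question for entire curves tangent to a foliation by curves, on the variety or on a subvariety of one of its jet spaces. Nothing is assumed about the dimension, the singularities or the canonical sheaf of the foliation. We prove that the reparametrizations of such a curve have a limit which is either of order at most 1, or has a special Zariski closure of Kodaira dimension at most 0. For these curves, Lang's conjecture is thus reduced to the case of order at most 1, which we leave open.

**Résumé.** Soit $f$ une courbe entière tangente à un feuilletage algébrique en courbes, en dimension quelconque et sans hypothèse sur les singularités. Ses reparamétrisations admettent une limite qui est d'ordre au plus 1, ou dont l'adhérence de Zariski est spéciale et de dimension de Kodaira au plus 0. Pour ces courbes, la conjecture de Lang se ramène ainsi au cas de l'ordre au plus 1, que nous laissons ouvert.

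**Key words.** Entire curve, Lang conjecture, foliation, jet differential, variational equation, Brody curve, Cauchy transform.

**MSC 2020 Classification.** 32Q45, 32H30, 32S65, 12H05.

## 0. Introduction

Let $X\subset\mathbb P=\mathbb P^M$ be a complex projective variety, possibly singular. An *entire curve* is a non constant holomorphic map $f:\mathbb C\to X$. We denote by $\mu_f$ the pull-back of the Fubini-Study form and put
$$T_f(r)=\int_1^r\mu_f(D(0,s))\,\frac{ds}s .$$
The curve has *order at most* 1 if $T_f(r)=O(r^{1+\varepsilon})$ for all $\varepsilon>0$. Birational properties of a variety always refer to a desingularization.

The Green-Griffiths-Lang conjecture [GG79, Lang86] predicts that the entire curves of a variety of general type lie in a proper algebraic subset. Its main consequence would be the following.

**(0.1) Conjecture** (Lang). *If every positive dimensional subvariety of $X$ is of general type, then $X$ contains no entire curve.*

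Demailly [Dem11] proved that entire curves in a variety of general type satisfy algebraic differential equations. In the last section of that paper he proposed to use such equations to lower the rank of a directed structure tangent to the curve. This induction ends with a structure of rank one, that is, a foliation by curves. Neither its singularities nor its canonical sheaf are then under control. We are concerned with this last step.

**(0.2) Definition.** *Let $f$ be an entire curve, $x_1,\dots,x_M$ its affine coordinates, and $x$ a non constant one. Let $K_f$ be the field generated over $\mathbb C$ by all $d^kx_i/dx^k$, $k\ge0$. We say that $f$ is* foliated *if $K_f$ has finite transcendence degree.*

The field $K_f$ does not depend on the choices. The curve is foliated if and only if it lifts to a Zariski dense leaf of a foliation by curves on some projective variety mapping to $X$. On a surface of general type every entire curve is foliated, by [Dem11].

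McQuillan [McQ98] proved that a foliation on a surface of general type has no Zariski dense entire leaf. Extensions to higher dimensions, such as [Bru99] and [GP13], make assumptions on the singularities. Recently Guo, Hou and Xie [GHX26] proved the Green-Griffiths-Lang conjecture for surfaces. They lift the curve to a foliation on a higher dimensional variety, show that typical leaves have linear area growth, and then compare nearby leaves. Their proof uses reduction of singularities of foliations, and the fact that over a surface every normal direction is negative.

Our main result is a growth restriction valid in every dimension. A *limit* of $f$ is an entire curve which is a locally uniform limit of curves $f\circ\psi_n$, with $\psi_n$ entire. The word *special* is used in the sense of Campana [Cam04].

**(0.3) Theorem.** *Every foliated entire curve has a limit $g$, foliated and with bounded derivative, which has one of the following properties.*

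(a) *The curve $g$ has order at most $1$.*

(b) *The Zariski closure of $g(\mathbb C)$ is special and has Kodaira dimension at most $0$.*

**(0.4) Corollary.** *Assume that every positive dimensional subvariety of $X$ is of general type. If $X$ contains a foliated entire curve, then it contains one with bounded derivative and of order at most $1$.*

This falls short of (0.1) in two respects: we do not treat curves which are not foliated, and we do not exclude alternative (a). It is natural to expect that an entire curve of order less than 2 forces the existence of a rational curve (compare [CW16]). By (0.4), knowing this for order at most 1 would settle (0.1) for all foliated curves.

The proof goes as follows. In section 1 we pass to a minimal closed family of curves, so that every Brody limit satisfies the same differential equations. In section 2 we show that the variational equation along these curves has meromorphic solutions with controlled zeros and poles. No reduction of singularities is needed. If (b) fails, a slope argument gives a flat subbundle of the conormal bundle of positive degree. In section 3 we show that this is impossible on a disc of large area over which the area is spread with dimension greater than 1. Indeed, the Cauchy transform of the relevant divisor becomes continuous in the limit and vanishes on its own support. In section 4 a maximization argument produces either such a disc or a curve of order at most 1.

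The use of the variational equation (the Bott connection) comes from [McQ98] and [Bru99]. Cauchy transforms of the area are used for surfaces in [GHX26], and transforms vanishing on their support are studied in [TV06]. Lemma 2.4 combines Hurwitz's recursion [Hur89, DL84] with an auxiliary polynomial argument in the manner of [Bos01]. Lemmas 1.6 and 3.1 are in the spirit of [Duv08] and [CH66] respectively. The proof relies only on classical results.

## 1. Minimal families of entire curves

We put $dd^c=\frac i{2\pi}\partial\bar\partial$ and write $\mu_f=\pi^{-1}\|f'\|^2d\lambda$, where $\lambda$ is Lebesgue measure. The letters $C,c$ denote positive constants which may change from line to line. The mean value inequality [MS04, Lemma 4.3.1] gives $\varepsilon_0>0$ such that
$$\mu_f(D(t,\rho))\le\varepsilon_0\ \Longrightarrow\ \|f'(t)\|^2\le C\rho^{-2}\mu_f(D(t,\rho)).\tag{1.1}$$

An *$R$-cell* of a holomorphic map $h$ is a disc $D(s,R\rho)$ such that $\|h'(s)\|=1/\rho$ and $\|h'\|\le2/\rho$ on the disc. We use Brody's lemma [Bro78] in the following form: *if $h$ is holomorphic near $\overline D(t,r)$ and $r\|h'(t)\|\ge2R$, then $D(t,r)$ contains an $R$-cell with $\rho\le1/\|h'(t)\|$.* To see this, start from $t$ and move, as long as possible, to a point within distance $R\rho$ where the derivative has doubled.

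Let $\mathcal E$ be the space of entire curves in $\mathbb P$, with the topology of locally uniform convergence. The set
$$\mathcal B=\{f\ ;\ \|f'(0)\|=1,\ \|f'\|\le2\}$$
is compact. A *family* is a non empty closed subset $\mathcal M\subset\mathcal E$ which is stable under composition with non constant entire functions. It is a Baire space. Polynomial approximation gives the following compactness property.

**(1.2)** *Let $f_n\in\mathcal M$, let $\psi_n$ be holomorphic functions on discs, and suppose that $f_n\circ\psi_n$ has an $R_n$-cell, with $R_n\to\infty$. After rescaling these cells to $D(0,R_n)$, a subsequence converges to an element of $\mathcal M\cap\mathcal B$.*

In particular every family meets $\mathcal B$. By Zorn's lemma every family contains a minimal one. From now on $\mathcal M$ is minimal.

By a *jet differential* of weight $m$ and twist $\ell$ we mean a section $\sigma$ of $E_{k,m}T^*_{\mathbb P}\otimes\mathcal O(\ell)$ for some $k$ (see [Dem95]). Thus $\sigma(f)$ is a holomorphic section of $f^*\mathcal O(\ell)$, and
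$$\sigma(f\circ\psi)=(\psi')^m\,\sigma(f)\circ\psi,\qquad dd^c\log|\sigma(f)|^2=\operatorname{div}\sigma(f)-\ell\mu_f.\tag{1.3}$$
If $\|f'\|\le2/\rho$ on $D(t,\rho)$, Cauchy's estimates give $|\sigma(f)(t)|\le C\rho^{-m}$. By Jensen's formula, the number $n(t,\tau)$ of zeros of $\sigma(f)$ in $D(t,\tau)$ satisfies
$$n(t,\tau)\log2\le\log\frac{\sup_{D(t,2\tau)}|\sigma(f)|}{|\sigma(f)(t)|}+\ell\int_0^{2\tau}\mu_f(D(t,s))\frac{ds}s.\tag{1.4}$$

The condition $\sigma(f)\equiv0$ is closed and stable under composition. It therefore holds for all $f\in\mathcal M$ or for none. In the second case we say that $\sigma$ is *non zero*. In particular all curves of $\mathcal M$ have the same Zariski closure $V$.

Every $d^kx_i/dx^k$ is a quotient of two jet differentials of the same weight and twist. Hence the fields $K_f$, $f\in\mathcal M$, are all identified with one field $K\supset\mathbb C(V)$. It carries the derivation $\nabla=d/dx$, whose constants are $\mathbb C$. Once $f$ is chosen we regard elements of $K$ as meromorphic functions of $t\in\mathbb C$, so that $\varphi'=x'\,\nabla\varphi$.

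**(1.5) Lemma.** *Let $\sigma$ be non zero of weight $m$. There are $R\ge4$ and $c>0$ such that every $R$-cell $D(s,R\rho)$ of a curve $f\in\mathcal M$ contains a point $t\in D(s,\rho)$ with $|\sigma(f)|\ge c\rho^{-m}$ on $D(t,c\rho)$.*

*Proof.* Otherwise take counterexamples with $R\to\infty$ and $c\to0$. By (1.2) they have a limit $g\in\mathcal M$. Since $\sigma(g)$ is non zero at some point of the unit disc, we get a contradiction. ∎

**(1.6) Lemma.** *Let $f\in\mathcal M$ and let $S\subset\mathbb C$ be closed and discrete. Assume that no map $f\circ\psi$, with $\psi$ a holomorphic immersion of a disc into $\mathbb C\smallsetminus S$, has an $R$-cell. Then*
$$\mu_f(D(0,r))\le C_R\big(1+\#(S\cap D(0,2r))\big).$$

*Proof.* Let $\pi_0$ and $\pi_S$ be the Poincaré area forms of $\Delta=D(0,2r)$ and $\Delta\smallsetminus S$, normalized by $dd^c\log\pi=\pi$. Brody's lemma, applied on the universal cover of $\Delta\smallsetminus S$, gives $\mu_f\le C_R\pi_S$.

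The function $u=\log(\pi_S/\pi_0)$ is non negative and tends to $0$ on $\partial\Delta$. Moreover $dd^cu=\pi_S-\pi_0-\sum_{s\in S\cap\Delta}\delta_s$. If $G\ge0$ is the Green function of $\Delta$, it follows that
$$\int G(t,\cdot)\,(\pi_S-\pi_0)\le\sum_{s\in S\cap\Delta}G(t,s).$$
The average of $G(t,\cdot)$ over $t\in D(0,r)$ is at most $C$ on $\Delta$ and at least $c$ on $D(0,r)$. This gives the required bound for $\pi_S(D(0,r))$. ∎

**(1.7) Corollary.** (a) *If $\varphi\in K$ is non constant, there is $C$ such that for all $f\in\mathcal M$*
$$\mu_f(D(0,1))\le C\big(1+\#\{t\in D(0,2)\ ;\ \varphi(t)\in\{0,1,\infty\}\}\big).$$

(b) *Assume that some curve of $\mathcal M$ has bounded derivative and order greater than $1$. Let $\sigma_k$, $k\ge k_0$, be non zero jet differentials whose weights $m_k$ and twists $\ell_k$ are $o(k)$. Consider the curves $g\in\mathcal M$ having a point at which every $\sigma_k(g)$ vanishes to order at least $k$. They form a meagre subset of $\mathcal M$.*

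*Proof.* (a) Along each $g\in\mathcal M\cap\mathcal B$ the function $\varphi$ takes one of the three values, by Picard's theorem. By the argument principle this persists for nearby maps. By (1.2) there is $R$ such that $\varphi$ takes one of these values in every $R$-cell of every map $f\circ\psi$. Now apply (1.6).

(b) Fix $r_0$. Let $\mathcal G$ be the closed set of curves $g$ for which every $\sigma_k(g)$ has a zero of order at least $k$ in $\overline D(0,r_0)$. It suffices to show that the interior $U$ of $\mathcal G$ is empty.

Suppose not. By minimality, for each $g\in\mathcal M\cap\mathcal B$ there is a non constant polynomial $P$ with $g\circ P\in U$. Then $f\circ P\in U$ for all $f\in\mathcal M$ close enough to $g$ on a suitable closed disc. By (1.3), for $k$ large, $\sigma_k(f)$ has a zero of order at least $k/(2\deg P)$ in $P(\overline D(0,r_0))$. By polynomial approximation the same holds for maps $f\circ\psi$ close to $g$ on such a disc.

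By compactness and (1.2), there are $R$ and $e$ with the following property. For $k$ large, every $R$-cell of a map $f\circ\psi$ contains a zero of $\sigma_k(f\circ\psi)$ of order at least $k/e$.

Take $f\in\mathcal M$ with bounded derivative and of order greater than 1. Apply (1.6) to the set of zeros of $\sigma_k(f)$ of order at least $k/e$, and integrate against $dr/r$. Since $\sigma_k(f)$ is bounded, Jensen's formula gives
$$T_f(r)\le C\log r+C\frac{\ell_k}kT_f(2r)+C_k,$$
with $C$ independent of $k$. As $T_f(r)=O(r^2)$, we have $T_f(2r)\le5T_f(r)$ along a sequence $r\to\infty$. Fixing $k$ large, we get $T_f(r)=O(\log r)$ along this sequence. Then $f$ has finite area, a contradiction. ∎

## 2. The variational equation at singular points

In sections 2 and 3 we assume that the curves of $\mathcal M$ are foliated, and that one of them has bounded derivative and order greater than 1. We also make the following assumption on a desingularization $\widetilde V$ of $V$.

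**(2.1)** *There are a non zero form $\Omega=dy_1\wedge\dots\wedge dy_j$ with $j\ge1$ and $y_i\in\mathbb C(V)$, an integer $l\ge1$, and $\varphi_0,\varphi_1\in\mathbb C(V)^*$ with non constant ratio, such that $\varphi_0\Omega^{\otimes l}$ and $\varphi_1\Omega^{\otimes l}$ are holomorphic on $\widetilde V$.*

This holds if $V$ has positive Kodaira dimension. It also holds if $V$ is not special. In that case $\widetilde V$ carries a Bogomolov sheaf, which is generically the pull-back of the canonical sheaf of the base of a fibration [Cam04, §2].

Let $N=q+1$ be the transcendence degree of $K$. By the differential primitive element theorem [Kol73, Ch. II], we can write $K=\mathbb C(x,y,\nabla y,\dots,\nabla^qy)$, with a single irreducible relation
$$P(x,y,\nabla y,\dots,\n^qy)=0 .$$
A *model* is a smooth projective variety with function field $K$ and a morphism to $\widetilde V$. The derivation $\nabla$ defines a foliation on each model, and every curve of $\mathcal M$ lifts to a Zariski dense curve tangent to it.

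The Lie derivative $L_\nabla$ acts on the conormal space
$$\mathcal N=\{\alpha\in\Omega^1_{K/\mathbb C}\ ;\ \alpha(\nabla)=0\}.$$
Fix a Jordan-Hölder filtration $(\mathcal N_i)$ of this differential module and an adapted basis $\omega_1,\dots,\omega_q$. Write $L_\nabla\omega_i=\sum a_{ij}\omega_j$. The *variational equation* along $f\in\mathcal M$ is
$$\Xi'=x'(a_{ij})\,\Xi,$$
where $\Xi$ is an invertible $q\times q$ matrix.

If $u_1,\dots,u_q$ are local independent first integrals, the matrix defined by $\omega_i=\sum\Xi_{ij}du_j$ is a solution. For $\alpha=\sum\psi_i\omega_i$ we let $[\alpha]$ be the row vector $(\psi_i)\Xi$, so that $[\alpha]'=x'[L_\nabla\alpha]$. This notation extends to $\Lambda^\bullet\mathcal N$. The contraction $\alpha_0=\iota_\nabla\Omega$ is a non zero decomposable element of $\Lambda^{j-1}\mathcal N$.

**(2.2) Proposition.** *There is a non zero jet differential $Q$ such that for every $f\in\mathcal M$:*

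(a) *$\Xi$ is meromorphic on $\mathbb C$, and both $Q(f)\,\Xi$ and $Q(f)\,\Xi^{-1}$ are holomorphic;*

(b) *$\varphi_i\,(x'[\alpha_0])^{\otimes l}$ is holomorphic for $i=0,1$.*

We need two lemmas. A prime divisor $E$ on a model is *transverse* if it is not invariant under the foliation. Near a general point of $E$ there are then coordinates $(s,u_1,\dots,u_q)$ in which $E=\{s=0\}$ and the leaves are $u=\text{const}$. Let $\omega=\omega_1\wedge\dots\wedge\omega_q$. We denote by $\operatorname{ord}_E\omega$ the order along $E$ of its coefficient on $du_1\wedge\dots\wedge du_q$.

**(2.3) Lemma.** *There are finitely many $z_i\in K^*$ and a constant $C$ such that*
$$|\operatorname{ord}_E\omega|\le C\sum_i|\operatorname{ord}_Ez_i|$$
*for all transverse divisors $E$ on all models.*

*Proof.* Fix a non constant $z\in K$. Put $\delta=(z/\nabla z)\nabla$ and define $h\in K$ by $L_\delta\omega=h\omega$. Let $E$ be transverse, with $a=\operatorname{ord}_Ez\ne0$. We may choose the coordinates so that $z=s^a$. Then $\delta=a^{-1}s\,\partial/\partial s$. Hence $h$ is regular along $E$ and takes there the constant value $(\operatorname{ord}_E\omega)/a$.

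We claim that only finitely many such values occur. We may assume that $h$ is non constant. Let $p\ge1$ be the least integer for which there is a relation
$$d(\delta^ph)=\sum_{0\le i<p}\beta_i\,d(\delta^ih),\qquad\beta_i\in K.\tag{$*$}$$
This relation does not depend on $E$.

The frame $(ds/s,du_1,\dots,du_q)$ is killed by $L_\delta$. The components $w_\nu$ of $dh$ in this frame are holomorphic and vanish on $E$, because $h$ is constant on $E$. They solve the equation $\delta^pw=\sum\beta_i\delta^iw$. By minimality of $p$, the matrix $(\delta^iw_\nu)_{i<p}$ has rank $p$.

On a general leaf this equation therefore has a basis of holomorphic solutions with vanishing orders $0<k_1<\dots<k_p$ at $s=0$. Cramer's rule shows that the $\beta_i$ are regular at $s=0$ and that
$$Y^p-\sum_i\beta_i(0)Y^i=\prod_i(Y-k_i/a).$$
Thus all $\beta_i$ are regular along $E$, and $\beta_0$ does not vanish identically on $E$.

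Choose one model on which $h$, the $\beta_i$ and the $\delta^ih$, $1\le i\le p$, are morphisms to $\mathbb P^1$. Let $\Sigma$ be the locally closed subset on which they are all finite, $\beta_0\ne0$, and $\delta^ih=0$ for $1\le i\le p$. By $(*)$, $dh$ vanishes on the smooth part of $\Sigma$. So $h$ takes finitely many values on $\Sigma$. A general point of $E$ maps into $\Sigma$, and the claim follows.

Now fix a model $Z$. Choose a basis $s_0,s_1,\dots$ of the sections of a very ample line bundle such that, outside $\{s_0=0\}$, the foliation is regular and $\omega$ has no zero or pole. Put $z_i=s_i/s_0$ for $i\ge1$. If some $\operatorname{ord}_Ez_i\neq0$, the claim gives the bound.

Otherwise the centre of $E$ is not contained in $\{s_0=0\}$. Near its general point, $\omega$ is a unit times $dv_1\wedge\dots\wedge dv_q$, where the $v_i$ are first integrals. Near a general point of $E$ the $v_i$ depend only on $u$. Hence $\operatorname{ord}_E\omega=0$. ∎

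Fix a dense Zariski open subset $Z^\circ\subset Z$, and a dense Zariski open subset $E^\circ$ of each transverse divisor $E$. A germ of a curve of $\mathcal M$ is *good* if its lift is centred in $Z^\circ$ or in some $E^\circ$.

**(2.4) Lemma.** *There is a curve in $\mathcal M$ all of whose germs are good.*

*Proof. Step 1: the germs lie in countably many algebraic families.* Given a germ, choose a local coordinate $t$ such that $x=x_0+t^e$, with $e\in\mathbb Z\smallsetminus\{0\}$. Put $\vartheta=t\,d/dt$. The relation $P=0$ becomes
$$\widetilde P(t,y,\vartheta y,\dots,\vartheta^qy)=0,$$
where $\widetilde P$ is a polynomial in $t^{\pm1}$, $x_0$ and the $\vartheta^iy$.

Since $K$ embeds in $\mathbb C((t))$, the partial derivatives of $\widetilde P$ with respect to the $\vartheta^iy$ do not all vanish along the germ. Write them as $p_it^\nu+O(t^{\nu+1})$, with some $p_i\ne0$.

For $\kappa$ large, write $y=y_0+t^\kappa w$, where $y_0$ collects the terms of degree at most $\kappa$ and $w=\sum_{k\ge1}w_kt^k$. Expand $\widetilde P$ at $y_0$. The terms which are non linear in $w$ carry a factor $t^{2\kappa-C}$. Since $y$ is a solution, $\widetilde P(y_0)=O(t^{\kappa+\nu+1})$. Division by $t^{\kappa+\nu}$ gives
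$$I(\vartheta)w=t\,G(t,w,\vartheta w,\dots,\vartheta^qw),\tag{2.5}$$
where $I(Y)=\sum p_i(Y+\kappa)^i$ and $G$ is a polynomial. For $\kappa$ large, $I$ has no positive integer root.

Fix $e,\kappa,\nu$ and a lower bound for the order of $y$. There are countably many such choices. Regard $x_0$ and the coefficients of $y_0$ as parameters. The equation has the shape (2.5) on a Zariski closed set of parameters, and the coefficients of $I$ and $G$ are polynomials in them.

Call a point of this set *admissible* if $I$ has no positive integer root and the resulting solution is a germ of a curve of $\mathcal M$. Every germ comes from an admissible point.

Let $\Sigma$ be an irreducible subvariety in which admissible points are dense. We will show that one of the following holds.

(i) The admissible points of a dense open subset of $\Sigma$ give good germs.

(ii) There is a sequence $\sigma_k$ as in (1.7b) which vanishes to order at least $k$ on the germs given by all admissible points of $\Sigma$.

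By Noetherian induction, countably many sequences then account for all germs which are not good. The lemma will follow from (1.7b) and Baire's theorem.

*Step 2: the generic solution.* Solve (2.5) over $\mathbb C(\Sigma)$ and put
$$\Delta_k=\prod_{1\le i\le k}I(i)^{\lfloor k/i\rfloor}.$$
The recursion expresses $I(k)w_k$ through products $w_{k_1}\cdots w_{k_r}$ with $\sum k_i\le k-1$, with coefficients of bounded degree in the parameters. For such indices $I(k)\prod\Delta_{k_i}$ divides $\Delta_k$. By induction,
$$\Delta_k\,w_{k_1}\cdots w_{k_r}\ \text{ is a polynomial of degree }\le Ck\log(2k)\quad\text{whenever }\textstyle\sum k_i\le k.\tag{2.6}$$

The generic solution specializes to the germs at admissible points. It therefore defines an embedding $K\subset\mathbb C(\Sigma)((t))$. Let $v=\operatorname{ord}_t$ be the induced valuation of $K$. Let $F\subset\mathbb C(\Sigma)$ be its residue field and $\tau$ the transcendence degree of $F$.

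Suppose that $\tau\ge N-1$. Then either $v$ is trivial or, by Zariski's theorem, its centre on some model is a prime divisor $E$. For general admissible points, the centre of the germ is given by a dominant rational map from $\Sigma$ to $Z$ or to $E$.

In the second case $E$ is transverse. Indeed, a leaf through a general point of an invariant divisor stays in that divisor, whereas our germs are Zariski dense. So (i) holds in both cases.

*Step 3: the case $\tau\le N-2$.* Let $R_L\subset K$ be the space of polynomials of degree at most $L$ in $x,y,\dots,\nabla^qy$. We have $\dim R_L\ge cL^N$ and $v\ge-CL$ on $R_L$.

Let $L\le k$ and $i<k$. Consider the space of coefficients of $t^i$ in the elements $\varphi\in R_L$ with $v(\varphi)\ge i$. By (2.6), after multiplication by a common denominator, these coefficients are polynomials on $\Sigma$ of degree at most $Ck\log(2k)$.

The ratio of any two non zero such coefficients lies in $F$. Restriction to a general $\tau$-dimensional linear section of $\Sigma$ is therefore injective on this space. That section has degree $\deg\Sigma$, so the space has dimension at most $C(k\log 2k)^{N-2}$.

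Consequently the requirement $v(\varphi)\ge k$ imposes at most $Ck^{N-1}(\log 2k)^{N-2}$ linear conditions on $R_L$. Take $L=\lceil k^{1-1/2N}\rceil$. For $k$ large we find a non zero $\varphi\in R_L$ with $v(\varphi)\ge k$. It vanishes to order at least $k$ on every admissible germ from $\Sigma$.

Write $x,y,\dots,\nabla^qy$ as quotients of jet differentials with a common denominator $\sigma$. Then $\sigma_k=\sigma^L\varphi$ is a non zero jet differential of weight and twist $O(L)=o(k)$. This proves (ii). ∎

*Proof of Proposition 2.2.* Enlarge the list $(z_i)$ of (2.3) so that each $\omega_j$ is a sum of forms $z_i\,dz_{i'}$. Let $Z^\circ$ be the set where the foliation is regular and the $\omega_j$ form a frame of its conormal bundle. For $E$ transverse, let $E^\circ$ be the set of smooth points of $E$ where the foliation is regular and transverse to $E$, and which lie on no other component of the zeros and poles of $\omega$ or of the $z_i$. Take $f$ as in (2.4).

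At a germ centred in $Z^\circ$, the matrix $\Xi$ is holomorphic and invertible. At a germ centred in $E^\circ$ we may take $\Xi_{ij}=\omega_i(\partial/\partial u_j)$. The pole orders of these entries along $f$ are at most $C\sum|\operatorname{ord}_tz_i|$. By (2.3), so is $|\operatorname{ord}_t\det\Xi|$.

Thus $\Xi$ is locally meromorphic everywhere, hence meromorphic on $\mathbb C$. Assertion (a) holds for $f$ if $Q$ is a high power of the product of the numerators and denominators of the $z_i$.

In both cases we have coordinates $(s,u)$ adapted to the foliation, and $\partial/\partial s=(\partial x/\partial s)\nabla$. Contracting each factor of the holomorphic tensor $\varphi_i\Omega^{\otimes l}$ with $\partial/\partial s$ gives (b) for $f$.

Properties (a) and (b) are stable under composition with entire functions. They are also closed. Indeed, if $f_n\to f$, surround a given point by a small circle avoiding the zeros along $f$ of all denominators involved. Suitably normalized solutions $\Xi_n$ converge near this circle. By the maximum principle, the holomorphic expressions in (a) and (b) converge inside it. By minimality, (a) and (b) hold on all of $\mathcal M$. ∎

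Call a subspace $W\subset\mathcal N$ *flat* if it is stable under $L_\nabla$. If $\alpha$ generates $\det W$, then $L_\nabla\alpha=h\alpha$ for some $h\in K$. Hence $[\alpha]$ is a constant vector times a meromorphic function $J$, with $J'/J=x'h$.

Let $J_i$ be the function attached to $\mathcal N_i$ and to its generator $\omega_1\wedge\dots\wedge\omega_{\dim\mathcal N_i}$. Put $b_i=J_i'/J_i$. By (2.2a),
$$|\operatorname{ord}_tJ_i|\le q\operatorname{ord}_tQ(f).\tag{2.7}$$
By the Jordan-Hölder theorem, the function attached to any flat subspace has the form
$$J=\text{const}\cdot\varphi\prod_iJ_i^{e_i},\qquad\varphi\in K^*,\ e_i\in\mathbb Z,\tag{2.8}$$
where $\varphi$ and the $e_i$ do not depend on $f$.

After multiplying $Q$ by suitable denominators, we may assume that each $Qb_i$ is a jet differential. Its weight exceeds that of $Q$ by one. Lemma 1.5 and Cauchy's estimates then give the following.

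**(2.9)** *For a fixed large $R$, every $R$-cell $D(s,R\rho)$ of a curve $f\in\mathcal M$ contains a point $t$ such that $|b_i(t)|\le C/\rho$ for all $i$, and $|Q(f)|\ge c\rho^{-m}$ on $D(t,c\rho)$. Here $m$ is the weight of $Q$.*

## 3. Degrees of subbundles on discs of large area

We first show that, on average, a jet differential cannot decay much faster than exponentially along a curve with bounded derivative.

**(3.1) Lemma.** *Let $\sigma$ be non zero. There are $A_\sigma$ and $C$ with the following property. If $f\in\mathcal M$ and $r\ge2$ satisfy $\|f'\|\le1$ on $D(0,5r)$ and $\mu_f(D(0,r))\ge A_\sigma$, then*
$$\frac1{r^2}\int_{D(0,r)}\big|\log|\sigma(f)|\big|\,d\lambda\le Cr\log r.$$

*Proof.* Take $R$ as in (1.5), and put $L=4R$ and $A_\sigma=L^2$. Some point of $\overline D(0,r)$ has $\|f'\|\ge L/r$. For $t\in D(0,r)$, consider the continuous function
$$\tau\longmapsto\max_{|s-t|\le\tau}(\tau-|s-t|)\|f'(s)\|.$$
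It is at most $\tau$, and it is at least $L$ for $\tau=3r$. Choose $\tau\in[L,3r]$ where it equals $L$, and let $s$ attain the maximum. Then $d=\tau-|s-t|\ge L$.

Brody's lemma gives an $R$-cell inside $D(s,d/2)$. By (1.5) there is a point $s_1\in D(t,\tau)$, at distance at least 1 from the boundary, with $|\sigma(f)(s_1)|\ge cr^{-m}$.

On $D(t,\tau)$ we have $|\sigma(f)|\le C_0$ and
$$\|f'(w)\|\le\min\Big(1,\frac L{\tau-|w-t|}\Big)\le\frac C{y(w)},\qquad y(w)=1+\frac{\tau^2-|w-t|^2}\tau .$$
A direct computation gives $\Delta\log y\le-4/y^2$. By (1.3), for a suitable constant $C_1$, the function
$$U=\log\frac{C_0}{|\sigma(f)|}+C_1\log y$$
is non negative and superharmonic on $D(t,\tau)$. Moreover $U(s_1)\le C\log r$.

By the Riesz representation, a non negative superharmonic function on the unit disc is, at any point $w$, at least $c(1-|w|)$ times its mean on $D(0,1/2)$. The mean of $U$ on $D(t,\tau/2)$ is thus at most $Cr\log r$. We conclude by covering $D(0,r)$ with such discs with bounded overlap, using Besicovitch's theorem. ∎

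**(3.2) Definition.** *Let $1<\gamma\le3/2$, let $p\ge1$ be an integer, and put $k=p+2$. A curve $f\in\mathcal M$ is $(\gamma,p)$-balanced, with area $A=\mu_f(D(0,1))$, if:*

(a) *$\mu_f(D(t,\rho))\le A\rho^\gamma(1+|t|)^p$ for all $t\in\mathbb C$ and $\rho\le1$;*

(b) *there is a bounded open set $U\supset D(0,5)$ such that, for each $i$, the difference between $b_i$ and the sum of its polar parts in $U$ has $k$-th derivative bounded by $1$ on $D(0,3)$.*

**(3.3) Proposition.** *The areas of $(\gamma,p)$-balanced curves are bounded by a constant $A(\gamma,p)$.*

*Proof.* Suppose that $f_n$ is $(\gamma,p)$-balanced, with area $A_n\to\infty$. By (1.1) and (3.2a),
$$\|f_n'(t)\|\le CA_n^{1/\gamma}(1+|t|)^p.\tag{3.4}$$
After extraction, $\mu_{f_n}/A_n$ converges to a measure $\mu$. It satisfies $\mu(\overline D(0,1))\ge1$, and $\mu(D(t,\rho))\le C\rho^\gamma$ locally. In particular its support has infinitely many points in $D(0,3)$.

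Apply (3.1) after rescaling by a constant multiple of $A_n^{1/\gamma}$. For every non zero $\sigma$, the integral of $\big|\log|\sigma(f_n)|\big|$ over $D(0,5)$ is $O(A_n^{1/\gamma}\log A_n)=o(A_n)$. By (1.3), if $\ell$ is the twist of $\sigma$,
$$A_n^{-1}\operatorname{div}\sigma(f_n)\longrightarrow\ell\mu\quad\text{on }D(0,5).\tag{3.5}$$

*Step 1: $A_n^{-1}\operatorname{div}J_i\to0$ on $D(0,3)$.* Fix $i$. Let $t_j$ and $m_j$ be the poles and residues of $b=b_i$ along $f_n$. Choose a smooth function $0\le\chi_1\le1$ with compact support in $D(0,5)$, equal to 1 on $D(0,4)$. Put
$$B_n(t)=\sum_j\frac{\chi_1(t_j)m_j}{t-t_j},\qquad H_n=b-B_n .$$
By (2.7) and (3.5), after extraction, $A_n^{-1}\chi_1\operatorname{div}J_i$ converges to a signed measure $\kappa$ with $|\kappa|\le C\mu$. Since $\gamma>1$, the Cauchy transform
$$B(t)=\int\frac{d\kappa(s)}{t-s}$$
is continuous.

Let $a\in D(0,3)\cap\operatorname{Supp}\mu$. The area of $f_n$ on each neighbourhood of $a$ tends to infinity. By Brody's lemma and (2.9) there are points $a_n\to a$ and numbers $\rho_n\le1$ such that
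$$|b(a_n)|\le C/\rho_n,\qquad|Q(f_n)|\ge c\ \text{ on }D(a_n,c\rho_n).$$
By (3.4) we have $\rho_n\ge cA_n^{-1/\gamma}$. In particular $b(a_n)=o(A_n)$.

Let $\nu_n(\tau)$ be the number of zeros of $Q(f_n)$ in $D(a_n,\tau)$. From (1.4), (3.2a) and (3.4) we get
$$\nu_n(\tau)\le C(A_n\tau^\gamma+\log A_n)\ \ (\tau\le1),\qquad\nu_n(\tau)\le CA_n\tau^{p+2}\ \ (\tau\ge1).\tag{3.6}$$
For fixed $\eta\le1$, (2.7) and integration by parts give
$$\sum_{|t_j-a_n|<\eta}\frac{|m_j|}{|t_j-a_n|}\le C\frac{\nu_n(\eta)}\eta+C\int_{c\rho_n}^\eta\nu_n(\tau)\frac{d\tau}{\tau^2}\le CA_n\eta^{\gamma-1}+o(A_n).$$
Hence $B_n(a_n)/A_n\to B(a)$, and so
$$H_n(a_n)/A_n\longrightarrow-B(a).\tag{3.7}$$

The function $H_n$ is holomorphic on $D(0,4)$. By (3.2b) and (3.6), on $D(0,3)$ we have
$$|H_n^{(k)}|\le1+k!\sum_{|t_j|\ge4}\frac{|m_j|}{(|t_j|-3)^{k+1}}\le CA_n.$$
Thus $H_n/A_n$ differs there from a polynomial of degree less than $k$ by a bounded function. Applying (3.7) at $k$ distinct points $a$ shows that these polynomials are bounded too. After extraction, $H_n/A_n$ converges to a holomorphic function $H$ on $D(0,3)$.

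The function $B+H$ is continuous on $D(0,3)$ and holomorphic outside $\operatorname{Supp}\mu$. By (3.7) it vanishes on $\operatorname{Supp}\mu$. Radó's theorem [Rad24] says that a continuous function which is holomorphic outside its zero set is holomorphic. Therefore $\kappa=0$ on $D(0,3)$.

*Step 2: degrees.* Fix a smooth $\chi\ge0$ with compact support in $D(0,3)$, equal to 1 on $D(0,2)$. The order of a meromorphic vector is the least order of its components. For a meromorphic function or vector $F$ defined along each $f_n$, put
$$\deg F=\lim_nA_n^{-1}\sum_t\chi(t)\operatorname{ord}_tF,$$
the limit being taken along a fixed non principal ultrafilter. By (3.5),
$$\deg\varphi=0\quad(\varphi\in K^*),\qquad\deg x'=0.\tag{3.8}$$

For a subspace $W\subset\mathcal N$ we can therefore define $\deg W=\deg[\alpha]$, where $\alpha$ is any generator of $\det W$. This number is finite by (2.2a) and (3.5).

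Choose $\alpha$ with one Plücker coordinate equal to 1. Then (2.2a) gives $\operatorname{ord}_t[\alpha]\le q\operatorname{ord}_tQ(f_n)$. Hence $d=\sup_W\deg W$ is finite. By Step 1 and (2.8), *every flat subspace has degree $0$.*

We next show that $d>0$. Put $\varphi=\varphi_1/\varphi_0$. By (3.8), the zeros of $\varphi$, the zeros of $\varphi-1$ and the poles of $\varphi$, counted with multiplicity and with weight $\chi/A_n$, have the same limit $\theta$. By (1.7a), $\theta>0$. Property (2.2b) reads
$$l\operatorname{ord}_t[\alpha_0]+l\operatorname{ord}_tx'+\operatorname{ord}_t\varphi_0\ge\max(0,-\operatorname{ord}_t\varphi).$$
Therefore $l\deg[\alpha_0]\ge\theta$. Since $\alpha_0$ is decomposable, $d>0$.

*Step 3: a flat subspace of positive degree.* Let $d_r$ be the supremum of the degrees of subspaces of dimension $r$. Let $r_0$ be the least $r$ with $d_r=d$. As $d_0=0$, we have $r_0\ge1$, and
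$$\eta=d-\max_{r<r_0}d_r\in\,]0,d].$$
Choose $W$ of dimension $r_0$ with $\deg W>d-\eta/3$. Its degree is positive, so it is not flat.

The $K$-linear map $W\to\mathcal N/W$ induced by $L_\nabla$ is thus non zero. Let $W'\subsetneq W$ be its kernel and $W''/W$ its image.

Near each point $t$, the vectors $[\alpha]$ attached to $W'\subset W\subset W''$ span saturated subbundles of the trivial bundle $\mathcal O^q$. The isomorphism $x'L_\nabla:W/W'\to W''/W$ is induced by $d/dt$. It is therefore a holomorphic map between the corresponding quotient bundles. Taking its determinant and using (3.8), we obtain
$$\deg W''-\deg W\ \ge\ \deg W-\deg W'\ >\ 2\eta/3 .$$
Hence $\deg W''>d$, a contradiction. ∎

## 4. Proof of the main theorem

The limits of the given foliated curve form a family. Let $\mathcal M$ be a minimal family contained in it.

Every $g\in\mathcal M$ is foliated. Indeed, choose affine coordinates in which $x$ is non constant along $g$. Along the given curve each $x_i$ satisfies a non trivial algebraic differential equation with respect to $x$. These equations pass to the limit, so $K_g$ has finite transcendence degree.

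Take $f\in\mathcal M$ with $\|f'\|\le1$. If (2.1) fails, then $f$ satisfies (0.3b). If $f$ has order at most 1, it satisfies (0.3a). We may therefore assume the hypotheses of sections 2 and 3. There are then $\varepsilon>0$ and a sequence $r\to\infty$ such that
$$\mu_f(D(0,r))\ge r^{1+4\varepsilon}.$$

*Step 1: a disc on which the regular parts of the $b_i$ are polynomially bounded.* By (1.4) and (2.7), the absolute values of the residues of $b_i$ in $D(0,5r)$ have sum $O(r^2)$. Let $B_i$ be the sum of the polar parts of $b_i$ in this disc, and put $H_i=b_i-B_i$.

The mean of $\log^+|B_i|$ on $D(0,5r)$ is $O(\log r)$. Also $\log^+|b_i|\le C+\big|\log|Q(f)|\big|$. By (3.1), the mean of $\log^+|H_i|$ on $D(0,5r)$ is $O(r\log r)$.

At a fixed point where $Q(f)\ne0$ we have $H_i=O(r^2)$. Jensen's formula centred at this point shows that the set
$$S=\{t\in D(0,2r)\ ;\ H_i(t)\in\{r^3,2r^3\}\text{ for some }i\}$$
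has $O(r\log r)$ elements.

The unit discs around points of $S$ carry area $O(r\log r)$. The rest of $D(0,r)$ is covered by $O(r\log^2r)$ discs
$$D\big(t,\tfrac1{10}\min(r,\operatorname{dist}(t,S))\big),\qquad t\in D(0,r),$$
since a bounded number suffices for each point of $S$ and each dyadic scale. For large $r$, one of them, say $D(t_0,\rho_0)$, has area at least $r^{3\varepsilon}$.

By Brody's lemma and (2.9), some point of $D(t_0,2\rho_0)$ is at distance at least $c$ from the poles and satisfies $|b_i|\le C$ for all $i$. At this point $H_i=O(r^2)$. The functions $H_i/r^3$ omit the values 1 and 2 on $D(t_0,10\rho_0)$. Schottky's theorem and Cauchy's estimates give, for each $k$,
$$|H_i^{(k)}|\le C_kr^3\rho_0^{-k}\quad\text{on }D(t_0,3\rho_0).\tag{4.1}$$
Put $\rho_1=\rho_0r^{-\varepsilon}$, and choose $t_1\in D(t_0,\rho_0)$ with $\mu_f(D(t_1,\rho_1))\ge cr^\varepsilon$.

*Step 2: an extremal disc.* Put $p_0=\lceil3/\varepsilon\rceil$, $p=2p_0$ and $k=p+2$. Choose a decreasing sequence $\gamma_j\to1$ with $\gamma_1=3/2$. Using (3.3), choose $1\le A_1<A_2<\cdots$ tending to infinity, with $A_j>A(\gamma_j,p)$.

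Let $\Phi$ be the continuous increasing function equal to $y^{2/3}$ on $[0,A_1]$ and proportional to $y^{1/\gamma_j}$ on $[A_j,A_{j+1}]$. Then $\Phi(y)\le y^{2/3}+y$, and $\Phi(y)=y^{1-o(1)}$ as $y\to\infty$. Consider
$$\Psi(t,\rho)=\frac{\Phi\big(\mu_f(D(t,\rho))\big)}\rho\Big(1+\frac{|t-t_1|}{\rho_1}\Big)^{-p_0},\qquad t\in\mathbb C,\ \ 0<\rho\le\rho_1 .$$

The first factor is at most $\rho^{1/3}+\rho\le2r$, while $\Psi(t_1,\rho_1)\ge1/r$. Hence $\Psi$ attains its maximum at a point $(t_2,\rho_2)$ with $|t_2-t_1|<\rho_0$. Put
$$g_r(t)=f(t_2+\rho_2t),\qquad A=\mu_{g_r}(D(0,1)),\qquad\Lambda=\rho_1/\rho_2\ge1 .$$
Maximality gives $\Lambda\,\Phi(A)\ge\Phi(cr^\varepsilon)$, as well as
$$\Phi\big(\mu_{g_r}(D(t,\rho))\big)\le\Phi(A)\,\rho\,(1+|t|/\Lambda)^{p_0}\qquad(t\in\mathbb C,\ \rho\le\Lambda).\tag{4.2}$$

*Step 3: for large $r$ we have $A<A_1$.* Suppose that $A_j\le A<A_{j+1}$. Then
$$\Phi(y)\ge\Phi(A)(y/A)^{1/\gamma_j}\ \ (y\le A),\qquad\Phi(y)\ge\Phi(A)(y/A)^{2/3}\ \ (y\ge A).$$
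Together with (4.2), this gives (3.2a) for $g_r$, with $\gamma=\gamma_j$.

Let $U$ be the preimage of $D(0,5r)$ under $t\mapsto t_2+\rho_2t$. The function occurring in (3.2b) is $\rho_2H_i(t_2+\rho_2t)$. By (4.1), its $k$-th derivative on $D(0,3)$ is at most
$$Cr^3\rho_2(\rho_2/\rho_0)^k\le Cr^{4-\varepsilon k}\le1 .$$
So $g_r$ is $(\gamma_j,p)$-balanced, with area greater than $A(\gamma_j,p)$. This contradicts (3.3).

*Step 4: passage to the limit.* Since $A<A_1$, we have $\Lambda\to\infty$. By (4.2), for $|t|\le\Lambda$ and $\rho\le\Lambda$,
$$\mu_{g_r}(D(t,\rho))\le CA\rho^{3/2}$$
whenever the right-hand side is at most $A_1$. By (1.1), the derivatives of the $g_r$ are uniformly bounded on $D(0,\Lambda)$.

Moreover $A$ is bounded below. Otherwise fix a large $\rho$. For $A$ small enough, (1.1) would give $\|g_r'\|^2\le CA\rho^{-1/2}$ on the unit disc. This implies $A\le CA\rho^{-1/2}$, which is absurd.

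A subsequence of $(g_r)$ therefore converges to a non constant curve $g\in\mathcal M$ with bounded derivative. Letting $\Lambda\to\infty$ in (4.2), we get
$$\Phi\big(\mu_g(D(t,\rho))\big)\le\Phi(A_1)\,\rho\qquad\text{for all }t\in\mathbb C,\ \rho>0 .$$
Hence $\mu_g(D(0,\rho))\le\rho^{1+o(1)}$, and $g$ has order at most 1. This proves Theorem 0.3.

If the given curve lies in $X$, so does $g$. Under the hypothesis of Corollary 0.4, alternative (0.3b) is impossible, and the corollary follows. ∎
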